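\documentclass[11pt,letterpaper]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\wT}{\widetilde{T}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tp}{top}

\begin{document}

\title[Planar polynomials beyond the fourth-root bound]{Planar polynomials in characteristic two beyond the fourth-root bound}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Planar functions on a finite field $\FF_q$ of even order describe relative difference sets in abelian groups and the projective planes attached to them. Bartoli and Schmidt proved that planar polynomials of degree at most $q^{1/4}$ are affine. We extend this range to $(q/4)^{1/3}$ and, for monomials, to the optimal bound $q^{1/2}$. Without any restriction on the degree, we prove that every planar function in characteristic two is quadratic. This solves a problem of Zhou and shows that the associated planes are always commutative semifield planes. The proofs use congruences for character sums and a determinant identity in place of the Hasse-Weil bound.
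\end{abstract}

\maketitle

\section{Introduction and Results}

For odd $q$, Dembowski and Ostrom~\cite{DemOst} obtained projective planes from the functions on $\FF_q$ whose nontrivial difference maps are all bijective. No such function exists for even $q$, and the appropriate substitute was found by Zhou~\cite{Zho}. Throughout this paper $q=2^n$, and $f:\FF_q\to\FF_q$ is \emph{planar} if
\[
x\mapsto f(x+a)+f(x)+ax
\]
permutes $\FF_q$ for every nonzero $a\in\FF_q$.

We identify functions on $\FF_q$ with polynomials of degree less than $q$. Such a polynomial is \emph{affine} if each of its exponents has at most one nonzero binary digit, and \emph{quadratic} if each has at most two. Affine polynomials are planar, and one would like to know how small the degree of any other planar polynomial can be. After partial results in~\cite{SchZho,CauSchZho}, it was shown that this degree exceeds $q^{1/4}$, by M\"uller and Zieve~\cite{MulZie} for monomials and by Bartoli and Schmidt~\cite{BarSch} in general. The exponent $1/4$ is the limit of the Hasse-Weil bound for the curves involved, and we know of no later improvement, even for monomials. Our main result is the following.

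\begin{theorem}
\label{thm:degree}
Every planar polynomial in $\FF_q[X]$ of degree at most $(q/4)^{1/3}$ is affine.
\end{theorem}

This contains the theorem of~\cite{BarSch}, because $d^4\le 2^n$ implies $4d^3\le 2^n$ for all integers $d\ge 3$. The first step of the proof holds in every degree.

\begin{theorem}
\label{thm:quadratic}
Every planar function on $\FF_q$ is quadratic.
\end{theorem}

Theorem~\ref{thm:quadratic} solves~\cite[Problem~1]{Zho}. Its counterpart in characteristic three is false~\cite{CouMat}. To state a geometric consequence, recall that a relative difference set with parameters $(m,m,m,1)$ determines a projective plane of order $m$~\cite{GanSpe}. If $m$ is even and the group is abelian, then the group is $(\ZZ/4\ZZ)^n$~\cite{Gan}. The set is then represented by a planar function, and the plane is a commutative semifield plane if and only if this function is quadratic~\cite[Sections~2 and~3]{Zho}. We thus obtain the following.

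\begin{corollary}
For even $m$, the projective plane of every abelian relative difference set with parameters $(m,m,m,1)$ is a commutative semifield plane.
\end{corollary}

Schmidt and Zhou~\cite[Theorem~3.1]{SchZho} found planar monomials of degree $q^{1/2}+1$ for every square $q\ge 16$. We expect that Theorem~\ref{thm:degree} holds up to degree $q^{1/2}$, but we have not been able to prove this in general. For monomials we do reach this optimal bound.

\begin{proposition}
\label{pro:monomial}
Every planar monomial in $\FF_q[X]$ of degree at most $q^{1/2}$ is affine.
\end{proposition}

The list of planar exponents conjectured in~\cite{SchZho} is therefore correct up to $q^{1/2}$. By Theorem~\ref{thm:quadratic}, only exponents $2^i+2^j$ remain to be examined beyond this range.

We prove Theorem~\ref{thm:quadratic} by using the divisibility of character sums over $(\ZZ/4\ZZ)^n$ by powers of $1+\sqrt{-1}$. The values of these sums were determined in~\cite{SchZho}. Bounding an algebraic degree through divisibility is an idea that goes back to Rothaus~\cite{Rot}, and Beierle and Beyne~\cite{BeiBey} applied it to planar functions in odd characteristic. For quadratic functions we start from the dual form of the planarity condition, which was also used by Qu~\cite{Qu}. We turn it into a determinant identity resembling the hypothesis of the Jacobian conjecture~\cite{BasConWri}, and show that this identity fails in low degree.

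\section{Proof strategy}
\label{sec:strategy}

Here we develop the tools for Theorem~\ref{thm:degree} and Proposition~\ref{pro:monomial}. We take Theorem~\ref{thm:quadratic} for granted; its proof in Section~\ref{sec:quadratic} does not use this section.

Let $f$ be planar and not affine. After removing its affine part, we have
\[
f=\sum_{0\le i<j\le k}a_{ij}X^{2^i+2^j},
\]
where $k\ge1$ is chosen minimal, so that $2^k<\deg f$. Put $a_{ji}=a_{ij}$, $a_{00}=1$, and $a_{ii}=0$ for $i>0$. Then
\[
x\bullet v=\bigl(f(x+v)+f(x)+f(v)+xv\bigr)^{1/2}=\Bigl(\sum_{i,j}a_{ij}x^{2^i}v^{2^j}\Bigr)^{1/2}
\]
is a commutative $\FF_2$-bilinear product on $V=\FF_q$. It satisfies $x\bullet x=x$ and, as $f$ is planar, has no zero divisors. Let $R_v$ denote the map $x\mapsto v\bullet x$.

\begin{lemma}
\label{lem:det}
Let $v_1,\dots,v_n$ be a basis of $V$ over $\FF_2$. Then, in the ring $\FF_2[y_1,\dots,y_n]/(y_1^2,\dots,y_n^2)$, we have
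\[
\det(1+y_1R_{v_1}+\cdots+y_nR_{v_n})=1+y_1\cdots y_n.
\]
\end{lemma}

\begin{proof}
Write $v_i\bullet v_j=\sum_r\mu_{ij}^rv_r$. For $b\in\{0,1\}^n$, let $M(b)$ be the matrix with entries $\sum_rb_r\mu_{ij}^r$. It is symmetric with diagonal $b$. Since $R_v$ is surjective for $v\ne0$, it is nonsingular for $b\ne0$. Define
\[
g_r(y)=(1+y_r)\prod_{i<j}(1+\mu_{ij}^ry_iy_j),
\]
and note that
\[
g^b(y):=\prod_rg_r(y)^{b_r}=\prod_i(1+b_iy_i)\prod_{i<j}(1+M(b)_{ij}y_iy_j).
\]
In the expansion of $\det M(b)$, every permutation that differs from its inverse cancels against that inverse. Hence $\det M(b)$ is the coefficient of $y_1\cdots y_n$ in $g^b(y)$.

Take further variables $\theta_1,\dots,\theta_n$ of square zero and compare the coefficients of $\theta_1\cdots\theta_n$ in
\[
\sum_bg^b(\theta)g^b(y)=\prod_r\bigl(1+g_r(\theta)g_r(y)\bigr).
\]
On the left we get
\[
\sum_{b\ne0}g^b(y)=1+\prod_r(1+g_r(y))=1+y_1\cdots y_n.
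\]
On the right we may substitute $\theta=y+\eta$ and take the coefficient of $\eta_1\cdots\eta_n$ instead. Modulo terms of degree at least two in $\eta$, we have
\[
1+g_r(y+\eta)g_r(y)\equiv\eta_r+\sum_{i,j}\mu_{ij}^ry_i\eta_j,
\]
where we used $v_i\bullet v_i=v_i$. The coefficient in question is therefore the determinant of these $n$ linear forms in $\eta$, as required.
\end{proof}

We now extend scalars to $\FF_q$. The maps $x\mapsto x^{2^s}$ identify $V\otimes\FF_q$ with the space of vectors $(x_s)$ indexed by $s\in\ZZ/n\ZZ$, and the product becomes
\begin{equation}
(x\bullet v)_{s+1}=\sum_{i,j}a_{ij}^{2^s}x_{s+i}v_{s+j}. \label{eqn:product}
\end{equation}
We write $e_s$ for the unit vectors. Define
\[
T_m(v_1,\dots,v_m)=\sum_{\sigma\in S_{m-1}}\Tr\bigl(R_{v_{\sigma(1)}}\cdots R_{v_{\sigma(m-1)}}R_{v_m}\bigr),
\]
which has one summand for each cyclic order of the arguments.

\begin{lemma}
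\label{lem:trace}
For $1\le m<n$, the form $T_m$ vanishes on $V\otimes\FF_q$.
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_m$ be variables of square zero. The coordinates of $\sum_lt_lv_l$ have square zero and generate an ideal whose $n$-th power vanishes. Lemma~\ref{lem:det} therefore gives $\det(1+\sum_lt_lR_{v_l})=1$. By the cycle expansion of the determinant, the coefficient of $t_1\cdots t_m$ is the sum, over all partitions of $\{1,\dots,m\}$, of the product of the forms $T$ evaluated on the blocks. The claim follows by induction on $m$.
\end{proof}

Our strategy is to unroll the cycle $\ZZ/n\ZZ$. Formula~\eqref{eqn:product} also defines a product on sequences indexed by $\ZZ$. If $v$ has finite support, then $R_v$ is a matrix with finitely many nonzero entries. Let $\wT_m$ be the analogue of $T_m$ for such sequences.

Reducing indices modulo $n$, and adding entries that land in the same place, takes $R_v$ to the matrix of the reduced vector. We call this \emph{folding}. It preserves products and traces as long as no column index that occurs is congruent modulo $n$ to a different row index that occurs.

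\begin{proposition}
\label{pro:window}
Suppose that $n\ge\max\{3k+3,7\}$ and $1\le m<n$. If $v_1,\dots,v_m$ are supported on a common interval $[r,r+k+3]$, then $\wT_m(v_1,\dots,v_m)=0$.
\end{proposition}

\begin{proof}
The nonzero entries of $R_{e_p}$ lie in the rows $[p+1-k,p+1]$ and the columns $[p-k,p+k]$. For the matrices $R_{v_l}$, a column index minus a row index thus lies in $[-2k-4,3k+2]$. This interval contains no nonzero multiple of $n$, so the claim follows from Lemma~\ref{lem:trace} by folding.
\end{proof}

The exponent $1/3$ in Theorem~\ref{thm:degree} comes from the hypothesis of this proposition.

\section{Proof of Theorem~\ref{thm:quadratic}}
\label{sec:quadratic}

Let $f$ be planar. Regard $V=\FF_q$ as a vector space over $\FF_2$, and put $F=\sqrt f$, $x\circ v=\sqrt{xv}$, and $\Delta_aF(x)=F(x+a)+F(x)$. Then
\[
P_a(x)=\Delta_aF(x)+a\circ x
\]
permutes $V$ for all $a\ne0$. Quadratic polynomials are exactly the functions whose third differences vanish, so we have to show that $\Delta_u\Delta_v\Delta_wF=0$ for all $u,v,w$. This is automatic when $u,v,w$ are linearly dependent, and so we assume $n\ge3$.

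\begin{lemma}
\label{lem:span}
For all $x,u,v,w\in V$ we have $\Delta_u\Delta_v\Delta_wF(x)\in\langle u,v,w\rangle$.
\end{lemma}

\begin{proof}
We may assume that $u,v,w$ are independent and that $n\ge4$. Extend them in any way to a basis $v_1=u$, $v_2=v$, $v_3=w$, $v_4,\dots,v_n$. It suffices to show that the last coordinate of the third difference is zero. Translating the argument of $F$ preserves planarity, so it is enough to do this at the point $v_4+\cdots+v_{n-1}$.

Let $x_i\in\{0,1\}$ be the coordinates of $x$. The function
\[
H(x)=F(x)+\sum_{i<j}x_ix_j\,v_i\circ v_j
\]
has the same third differences as $F$. Following~\cite{Zho}, define $\delta:V\to(\ZZ/4\ZZ)^n$ by $\delta_i(x)=x_i+2H_i(x)$. Then $\delta(x+a)-\delta(x)-2P_a(x)$ does not depend on $x$.

Put $\zeta=\sqrt{-1}$, $\pi=\zeta-1$, and
\[
S(t)=\sum_{x\in V}\zeta^{t\cdot\delta(x)}\qquad\text{for $t\in(\ZZ/4\ZZ)^n$}.
\]
If $t$ has an odd entry, then $|S(t)|^2=2^n$, because $P_a$ is bijective for $a\ne0$. So $S(t)$ is a unit of $\ZZ[\zeta]$ times $\pi^n$, and $\pm S(t)\equiv\pi^n\pmod{\pi^{n+1}}$. If all entries of $t$ are even, then $S(t)\in\{0,2^n\}$ is divisible by $\pi^{n+1}$.

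Now consider
\[
\Sigma=\sum_{x\in V}\Bigl(\sum_{j=0}^3(-1)^j\zeta^{j\delta_n(x)}\Bigr)\prod_{i=4}^{n-1}\bigl(\zeta^{\delta_i(x)}-1\bigr).
\]
Expanding gives a signed sum of $2^{n-2}$ values $S(t)$, and $t$ has only even entries in exactly two of them. Hence $\pi^{n+1}$ divides $\Sigma$.

On the other hand, the sum over $j$ is $4$ if $\delta_n(x)=2$ and is $0$ otherwise, while $(\zeta^{\delta_i(x)}-1)/\pi\equiv x_i\pmod\pi$. Since $4\pi^{n-4}$ is a unit times $\pi^n$, the number of $x$ with
\[
x_4=\cdots=x_{n-1}=1,\qquad x_n=0,\qquad H_n(x)=1
\]
must be even. This says that $\Delta_u\Delta_v\Delta_wH_n$ vanishes at $v_4+\cdots+v_{n-1}$.
\end{proof}

\begin{lemma}
\label{lem:omega}
There is an alternating bilinear form $\omega$ on $V$ such that
\[
\Delta_u\Delta_v\Delta_wF=\omega(u,v)w+\omega(v,w)u+\omega(w,u)v\qquad\text{for all $u,v,w$}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:span}, a fourth difference in independent directions lies in the span of any three of them, and so is zero. Hence $C(u,v,w)=\Delta_u\Delta_v\Delta_wF$ is independent of $x$, trilinear, and alternating.

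For independent $u,v$, the map $C(u,v,\cdot)$ induces an endomorphism of $V/\langle u,v\rangle$ for which every nonzero vector is an eigenvector. It is therefore a scalar $\omega(u,v)$. Put $\omega(u,v)=0$ for dependent $u,v$. For $n\ge4$, we see that $\omega(u+u',v)=\omega(u,v)+\omega(u',v)$ by choosing $w\notin\langle u,u',v\rangle$. For $n=3$, this holds because $\omega(u,v)$ is the trace of $C(u,v,\cdot)$. The formula holds for independent $u,v,w$ by the definition of $\omega$, and otherwise both sides vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
Suppose that $\omega\ne0$, and let $Q$ be any quadratic form with polar form $\omega$. By Lemma~\ref{lem:omega}, the function $F(x)+Q(x)x$ is quadratic. Hence there is a bilinear product $\diamond$ with $a\diamond a=a$ such that, up to a summand depending only on $a$,
\begin{equation}
P_a(x)=a\diamond x+\bigl(Q(a)+\omega(a,x)\bigr)x+Q(x+a)a. \label{eqn:Pa}
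\end{equation}
We claim that
\begin{equation}
\omega(a,a\diamond x)=Q(a)\,\omega(a,x)\qquad\text{for all $a,x$}. \label{eqn:omega}
\end{equation}
We may assume that $\omega(a,\cdot)\ne0$. Its kernel gives a hyperplane $W$ of $V/\langle a\rangle$. Let $R$ be the endomorphism of $V/\langle a\rangle$ induced by $x\mapsto a\diamond x+Q(a)x$. Since $P_a(x+a)=P_a(x)+a$, the map~\eqref{eqn:Pa} induces a permutation of $V/\langle a\rangle$, which equals $R$ on $W$ and $R+1$ outside $W$. Hence $RW$ is a hyperplane, and $R+1$ maps the complement of $W$ onto the complement of $RW$. Taking differences gives $(R+1)W=RW$, and so $RW=W$. For $x\notin W$ we now have $Rx+x\notin W$, so that $Rx\in W$. Thus the image of $R$ lies in $W$, which is~\eqref{eqn:omega}.

Fix $x$ with $\omega(\cdot,x)\ne0$. The left-hand side of~\eqref{eqn:omega} is quadratic in $a$. If $\omega(u,x)=\omega(v,x)=0$ and $\omega(w,x)=1$, then the third difference of the right-hand side in the directions $u,v,w$ is $\omega(u,v)$. So $\omega$ vanishes on a hyperplane and has rank two.

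In suitable coordinates we may therefore take $Q(x)=x_1x_2$. Then~\eqref{eqn:omega} shows that $(a\diamond x)_2=0$ for all $x$ whenever $(a_1,a_2)=(1,0)$. As $n\ge3$, there is $a\ne0$ with $a_1=a_2=0$, and it is a sum of two such vectors. For this $a$, the second coordinate of~\eqref{eqn:Pa} vanishes identically, contradicting that $P_a$ is a permutation. Hence $\omega=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:degree}}

Suppose that $f$ is planar, not affine, and of degree at most $(q/4)^{1/3}$. We use the notation of Section~\ref{sec:strategy}. Since $2^k<\deg f$ and $\deg f\ge3$, we have $n\ge3k+3$ and $n\ge7$, so Proposition~\ref{pro:window} applies.

We work with sequences indexed by $\ZZ$ whose support is bounded above. Let $Y_p$ be the $p$-th coordinate. The \emph{indices} of a multilinear form are those $p$ for which $Y_p$ occurs in it, and $\tp$ denotes the largest index. The \emph{shift} $\varphi^{(s)}$ of a form $\varphi$ is obtained by replacing each $Y_p$ by $Y_{p+s}$ and raising the coefficients to the power $2^s$. Juxtaposition of linear forms means the exterior product, which is commutative here.

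We begin with a change of coordinates. Put
\[
Z_0=\sum_ja_{0j}Y_j,\qquad Z_s=Z_0^{(s)},\qquad K=\tp Z_0\le k.
\]
Then $Z_s$ has least index $s$, with coefficient $1$, and largest index $s+K$. So the $Z_s$ are again coordinates. Let $\hat e_s$ be the dual vectors, and write $Y_0=\sum_{u\ge0}\gamma_uZ_u$, where $\gamma_0=1$. Define symmetric bilinear forms by
\[
A(x,v)=Y_1(x\bullet v)=\sum_{i,j}a_{ij}x_iv_j,\qquad\beta(x,v)=Z_1(x\bullet v).
\]
They are related by
\begin{equation}
\beta=\sum_{u\ge0}a_{0u}^2A^{(u)},\qquad A=\sum_{u\ge0}\gamma_u^2\beta^{(u)}. \label{eqn:Abeta}
\end{equation}
The first equation gives $\beta(x,x)=Z_0(x)^2$ and $\beta(e_0,\cdot)=Z_0$. Hence $B=\beta+Z_0\otimes Z_0$ is alternating and has only positive indices.

Put $c_i=\beta(\hat e_i,\cdot)$. Then $c_0=Z_0$. For $i\ge1$ we have $c_i=B(\hat e_i,\cdot)$, and the indices of $c_i$ lie in $[1,i+k]$, because $\beta(e_p,e_r)=0$ for $|p-r|>k$. Let $I$ be the least $i\in[1,k]$ with $c_i\ne0$, and put $I=k+1$ if there is none. Let $D$ be the largest $u<I$ with $\gamma_u\ne0$.

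\begin{lemma}
\label{lem:normal}
We have $I\le k$ and $D+K\le k$, and all indices of $c_I$ exceed $I$. Moreover,
\begin{equation}
A=\sum_{u=0}^D\gamma_u^2\,Z_u\otimes Z_u+E,\qquad c_I=\gamma_I^2Z_I+E(e_I,\cdot), \label{eqn:normal}
\end{equation}
where $E$ is a bilinear form with indices in $[I,k]$.
\end{lemma}

\begin{proof}
By the choice of $I$, all indices of $B$ are at least $I$. Hence $c_I=B(e_I,\cdot)$, and all indices of $c_I$ exceed $I$ because $B$ is alternating. The second equation in~\eqref{eqn:Abeta} now gives~\eqref{eqn:normal} for a form $E$ whose indices are at least $I$.

Since $D<I$, the form $A(e_D,\cdot)$ has largest index $D+K$. Therefore $D+K\le k$, and the indices of $E$ are at most $k$. If $I=k+1$, then $E=0$. Comparing largest indices in $x_0^2=A(x,x)=\sum_{u\le D}\gamma_u^2Z_u(x)^2$ then gives $D=K=0$. Thus $A=Y_0\otimes Y_0$, contradicting that $f$ is not affine.
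\end{proof}

We compute $\wT_m$ in the new coordinates, in which
\[
Z_{s+1}(v\bullet x)=\sum_{i\ge0}c_i^{(s)}(v)\,Z_{s+i}(x).
\]
Consider the digraph on $\ZZ$ with an arc from $s$ to $s+i-1$, labelled $c_i^{(s)}$, for each $i\ge0$. A term of $\wT_m$ is a closed walk of length $m$, up to rotation, with the $m$ arguments assigned bijectively to its steps. For $m\ge3$, the terms in which an arc is repeated cancel in pairs, since exchanging the arguments on two copies of the arc changes their cyclic order. Hence
\begin{equation}
\wT_m=\sum_{s\in\ZZ}\ell_m^{(s)}\qquad(m\ge3), \label{eqn:walks}
\end{equation}
where $\ell_m$ is the sum of the products of the labels along the closed walks of length $m$ that have least vertex $0$ and repeat no arc. Listing the short walks, we find that $\wT_2=\sum_s(c_1\otimes c_1+c_2Z_1)^{(s)}$ and
\begin{align*}
\ell_3&=Z_1\bigl[c_3Z_2+c_2(c_1+c_1^{(1)})\bigr],\\
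\ell_4&=Z_1\bigl[c_4Z_2Z_3+c_3Z_2(c_1+c_1^{(1)}+c_1^{(2)})+c_2c_2^{(1)}Z_2+c_2c_1c_1^{(1)}\bigr].
\end{align*}
All indices in these expressions lie in $[1,k+4]$. Proposition~\ref{pro:window} therefore shows that $\wT_2$, $\wT_3$, and $\wT_4$ vanish identically. To exploit this we need the following observation.

\begin{lemma}
\label{lem:support}
Let $\Xi$ be an exterior form whose indices are finite in number and at least $2$. If $\sum_s(Z_1\Xi)^{(s)}=0$, then all indices of $\Xi$ are at most $K$.
\end{lemma}

\begin{proof}
Suppose that $t=\tp\Xi>K$. Then $Z_1\Xi$ has indices in $[1,t]$ and contains a monomial involving both $Y_1$ and $Y_t$. No other shift of $Z_1\Xi$ contains this monomial.
\end{proof}

\begin{lemma}
\label{lem:I3}
We have $I\ge3$.
\end{lemma}

\begin{proof}
Put $c=c_1$, $g=c+c^{(1)}$, and $b=c_2+c(e_2)Z_1$. As $B$ is alternating, the indices of $c$ are at least $2$ and those of $b$ are at least $3$. We must show that $b=c=0$.

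Identify $\sum\alpha_pY_p$ with $\sum\alpha_p\tau^p$ in the skew Laurent ring $\FF_q[\tau,\tau^{-1}]$, where $\tau\alpha=\alpha^2\tau$. This ring has no zero divisors. Let $*$ be its anti-automorphism that fixes $\FF_q$ and inverts $\tau$. With products taken in this ring, the equation $\wT_2(e_0,\cdot)=0$ reads
\begin{equation}
c^*c+b^*Z_1+Z_1^*b=0. \label{eqn:level2}
\end{equation}
If $b=0$, then $c=0$, so suppose that $b\ne0$. The three terms in~\eqref{eqn:level2} have degrees at most $\tp c-2$, at most $K-2$, and exactly $\tp b-1$, respectively. Hence
\begin{equation}
\tp b<\max\{\tp c,K\}. \label{eqn:topb}
\end{equation}

We return to exterior products and write $\iota_p$ for contraction with $e_p$. Put $\bar c_i=c_i+c_i(e_1)Z_1$. Then $\ell_3=Z_1\Xi_3$, where
\[
\Xi_3=\bar c_3Z_2+bg.
\]
By Lemma~\ref{lem:support}, we have $\iota_p\Xi_3=0$ for all $p>K$. If $\tp c>K+1$, then $p=\tp c+1$ gives $\bar c_3(e_p)Z_2+g(e_p)b=0$ with $g(e_p)\ne0$. This is impossible, as $Y_2$ occurs in $Z_2$ but not in $b$. So $\tp c\le K+1$, and $\tp b\le K$ by~\eqref{eqn:topb}.

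Choose $\lambda\in\FF_q$ such that $h=g+\lambda Z_2$ has indices at most $K+1$. Note that $\lambda\ne0$ if and only if $\tp c=K+1$. Now
\[
\Xi_3=(\bar c_3+\lambda b)Z_2+bh.
\]
Applying $\iota_{K+2}$ shows that $\bar c_3+\lambda b$ is a multiple of $Z_2$, so that $\Xi_3=bh$. Applying $\iota_{K+1}$ then shows that $\tp h\le K$.

Next we substitute these relations into $\ell_4$, using $c\,c^{(1)}=ch+\lambda cZ_2$ and $g^{(1)}=h^{(1)}+\lambda^2Z_3$. This gives $\ell_4=Z_1\Xi_4$, where
\[
\Xi_4=Z_2\bigl[(\bar c_4+\lambda^3b)Z_3+\rho\bigr]+bch,\qquad\rho=b\,(b^{(1)}+\lambda h^{(1)}).
\]
By Lemma~\ref{lem:support}, the indices of $\Xi_4$ are at most $K$, and those of $bch$ and $\rho$ are at most $K+1$. A nonzero multiple of $Z_2$ is annihilated by $Z_2$ and so must involve $Y_{K+2}$. Hence the first summand of $\Xi_4$ vanishes. Multiplying it by $Z_3$ gives $Z_2Z_3\rho=0$, and applying $\iota_{K+2}\iota_{K+3}$ gives $\rho=0$.

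Thus $b^{(1)}+\lambda h^{(1)}$ is a multiple of $b$. Since $b^{(1)}$ is not, we have $\lambda\ne0$ and $\tp c=K+1$. Applying $\iota_{K+1}$ to $\Xi_4=bch$ now yields $bh=0$, say $h=\nu b$ with $\nu\in\FF_q$. Then $\rho=0$ forces $\lambda\nu^2=1$. With $\mu=1/\nu$ and $\psi=\mu(1+\tau)$, we obtain in the skew Laurent ring
\[
b=\psi c+\mu^3\tau Z_1,\qquad\psi\psi^*=\mu^3\tau+(\mu^3\tau)^*.
\]
Equation~\eqref{eqn:level2} therefore becomes
\[
(c+\psi^*Z_1)^*(c+\psi^*Z_1)=0.
\]
Hence $c=\psi^*Z_1$. But the right-hand side contains $\mu^{1/2}Y_0$, whereas the indices of $c$ are at least $2$. This contradiction shows that $b=0$.
\end{proof}

Every arc with a nonzero label either descends by $1$ or ascends by at least $I-1$. A closed walk of length $I$ thus has exactly one ascent, and by Lemma~\ref{lem:I3} and~\eqref{eqn:walks} we have
\begin{equation}
\wT_I=\sum_{s\in\ZZ}\ell_I^{(s)},\qquad\ell_I=c_IZ_1Z_2\cdots Z_{I-1}. \label{eqn:TI}
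\end{equation}
It remains to choose arguments for which only the term $s=0$ survives.

\begin{lemma}
\label{lem:far}
All indices of $c_I$ exceed $k+2$.
\end{lemma}

\begin{proof}
Suppose not. Let $t$ be the largest index of a factor of $\ell_I$. Then $K+2\le t\le\max\{k,I+K\}$ by Lemmas~\ref{lem:normal} and~\ref{lem:I3}. Put $r=\min\{t,k+2\}$, and let $U$ be the space of vectors supported on $[0,r]$ on which $Z_0$ vanishes. The least indices of $Z_0,Z_1,\dots,Z_{I-1},c_I$ are distinct and lie in $[0,r]$. So the factors of $\ell_I$ are linearly independent on $U$.

The space $U$ contains $v_1=e_1+a_{01}e_0$ and $v_2=e_r$. The only factor of $\ell_I$ that does not vanish on $v_1$ is $Z_1$. Some other factor does not vanish on $v_2$. This is clear if $r=t$, and otherwise $Z_{k+2-K}$ is such a factor. Hence there are $v_3,\dots,v_I\in U$ with $\ell_I(v_1,\dots,v_I)\ne0$.

All other terms of~\eqref{eqn:TI} vanish at these arguments. For $s\ge1$, every factor of $\ell_I^{(s)}$ vanishes on $v_1$. For $-I<s<0$, one factor is $Z_0$. For $s\le-I$, all indices are at most $t-I<r$, so every factor vanishes on $v_2$. Thus $\wT_I(v_1,\dots,v_I)\ne0$, contradicting Proposition~\ref{pro:window}.
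\end{proof}

In the remaining case we use one argument that lies outside the range of Proposition~\ref{pro:window}, and we justify the folding directly.

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
By Lemma~\ref{lem:far} and~\eqref{eqn:normal}, we have $\tp c_I=I+K>k$. For $m\in\ZZ$, put
\[
w_m=\sum_{u=0}^D\gamma_u^{2^{m-u}}e_{m-u}.
\]
This vector arises from $\hat e_m$ by deleting the coordinates of index at most $m-I$. Hence $Z_m(w_m)=1$, and
\begin{equation}
Z_s(w_m)=0\quad\text{unless $s=m$ or $m-D-K\le s\le m-I$}. \label{eqn:wm}
\end{equation}
Moreover,~\eqref{eqn:normal} gives
\begin{equation}
x\bullet v=\sum_sZ_s(x)Z_s(v)\,w_{s+1}+\sum_sE^{(s)}(x,v)\,e_{s+1}. \label{eqn:split}
\end{equation}

Put $M=I+K+D$, so that $M\le I+k\le2k$, and let $v=w_M$. The support of $v$ begins at $I+K$. We evaluate~\eqref{eqn:TI} at $(e_1,\dots,e_{I-1},v)$. The terms with $s>0$ vanish because of $e_1$, and those with $s<0$ vanish because of $v$. Therefore
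\[
\wT_I(e_1,\dots,e_{I-1},v)=c_I(v)\ne0.
\]

To contradict Lemma~\ref{lem:trace}, it suffices to show that folding preserves this value. Write $R_v=N+N'$, where $N'x=Z_M(x)w_{M+1}$. By~\eqref{eqn:wm}, the first sum in~\eqref{eqn:split} contributes to $N$ only for $I\le s\le k$. The second sum contributes only for $0<s\le M-I\le k$. It follows that, for $1\le p<I$, the nonzero entries of $R_{e_p}$, $N$, and $N'$ lie in the rows $[1-k,2k+1]$, and those of $R_{e_p}$ and $N$ lie in the columns $[-k,2k]$. Any such row and column differ by at most $3k+1<n$. So folding preserves every trace of the form $\Tr(R_{e_{p_1}}\cdots R_{e_{p_{I-1}}}N)$, and also each product $R_{e_p}N'$.

Finally, we have $R_{e_p}N'=0$ for $1\le p<I$, because $e_p\bullet w_{M+1}=0$. Indeed, in~\eqref{eqn:split} we have $Z_s(e_p)=0$ for $s\ge I$ and $Z_s(w_{M+1})=0$ for $s\le I$. Also, the supports of $e_p$ and $w_{M+1}$ are at distance at least $K+2>k-I$, so no $E^{(s)}$ contributes. Hence $N'$ does not contribute to the traces, either before or after folding. This gives $T_I\ne0$ with $I\le k<n$, the desired contradiction.
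\end{proof}

\section{Proof of Proposition~\ref{pro:monomial}}

Suppose that a monomial of degree at most $q^{1/2}$ is planar and not affine. By Theorem~\ref{thm:quadratic}, its degree is $2^i+2^k$ with $0\le i<k$, and then $n>2k$.

By~\eqref{eqn:product}, the value of $T_m$ at distinct unit vectors $e_p$, $p\in J$, is a sum of nonzero terms. There is one term for each closed walk in $\ZZ/n\ZZ$, up to rotation, that uses every $p\in J$ exactly once. A step that uses $p$ is of one of the types
\[
\text{(a) } p\to p-1,\qquad\text{(b) } p-k\to p-k+i-1,\qquad\text{(c) } p-i\to p-i+k-1.
\]
We give a set $J$ with $|J|<n$ for which there is exactly one such walk. This contradicts Lemma~\ref{lem:trace}.

First let $i=0$ and take $J=\{0,\dots,k-1\}$. All steps start in $[-k,k-1]$. From $[-k,-1]$ one can only descend, and no step starts at $-k-1$, since $n>2k$. So a closed walk stays in $[0,k-1]$. Its only possible step of type (c) is $0\to k-1$, and the walk is $0\to k-1\to k-2\to\cdots\to0$.

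Now let $i\ge1$ and take $J=\{1,\dots,i-1,k\}$. All steps start in $[1-k,k]$, and the elements of this interval are distinct modulo $n$. All steps also end there, except possibly the step $k-i\to2k-i-1$ of type (c) that uses $k$.

A walk that closes up in $\ZZ$ has $i$ steps with sum zero. It therefore has one step of type (b) and $i-1$ steps of type (a), and it must be $0\to i-1\to i-2\to\cdots\to0$.

Any other closed walk has total displacement $n$. It contains the exceptional step and continues from $2k-i-1-n$, which must lie in $[1-k,-i-2]$. The next step is then of type (b) and ends at $2k-2-n\in[i-k,-3]$. The step after that must be of type (c), and it ends at a positive vertex. As $k$ has been used, the remaining $i-3$ steps are all of type (a). The total displacement is thus
\[
(k-1)+(i-1)+(k-1)-(i-3)=2k<n,
\]
a contradiction. So the closed walk is unique in this case too. \qed

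\end{document}
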